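# A Wilks theorem for the nonparametric likelihood ratio in Gaussian mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hartigan showed in 1985 that the likelihood ratio for Gaussian location mixtures diverges when the means are unrestricted. We find its limit law when the alternative is an arbitrary mixture. In every dimension, and for every compactly supported true mixing distribution, the statistic is asymptotically normal. Under a finite mixture its mean and variance are asymptotic to universal multiples of $(\log n)^{d/2}$. Under a mixing distribution with an absolutely continuous part, they are asymptotically those of a chi-squared variable with $(\log n/\log\log n)^d/d!$ degrees of freedom. On the line, the test of "at most $r$ components" has the same null limit at every point of the null hypothesis, singular points included. We also obtain the exact asymptotic Hellinger risk of the nonparametric maximum likelihood estimator in both regimes.

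## 1. Introduction

Let $\phi$ be the standard normal density on $\mathbb R^d$, let $\phi_t=\phi(\cdot-t)$, and let $f_G=\int\phi_t\,dG(t)$. We observe independent $X_1,\dots,X_n$ with density $f_0=f_{G_0}$. Put
$$
\ell_n(G)=\sum_{i=1}^n\log\frac{f_G}{f_0}(X_i),\qquad \Lambda_n=2\max_G\ell_n(G),
$$
where $G$ ranges over all probability measures on $\mathbb R^d$. A measurable maximizer $\hat G$ is the nonparametric maximum likelihood estimator (NPMLE). We write $\hat f=f_{\hat G}$ and $H^2(f,g)=\int(\sqrt f-\sqrt g)^2$.

Mixture testing combines the three irregularities studied by Ekvall, Hössjer, Bottai and Albin [7]: boundary parameters, unidentifiable nuisance parameters and singular information. Their theory requires a tight limiting score process. No such process exists for the unrestricted problem.

### Previous results

- **Two components.** Hartigan [13] proved divergence. Building on Bickel and Chernoff [2], Liu and Shao [18] obtained a Gumbel limit, centred at $\log\log n$, for a two-component alternative on the line.
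- **Bounded means.** Suppose $G$ is confined to a fixed bounded set. Azaïs, Gassiat and Mercadier [1] found a tight limit when $G_0$ is a point mass. Zhang and Volgushev [23, 24] showed that the statistic is tight exactly when $G_0$ has finite support. The rate of divergence in the other case is left open in [23].
- **Unbounded means.** Jiang and Zhang [15] gave a polylogarithmic upper bound. For $d=1$ and $G_0=\delta_0$, they later proved a lower bound of order $\sqrt{\log n}$ and, under a growth restriction on the support, an upper bound of order $\log n$ [16].
- **Hellinger risk.** The bound $(\log n)^{d+1}/n$ of [22, 20] was recently improved to the sub-Gaussian minimax rate $(\log n)^d/n$ by Hundrieser and Manole [14] for $d=1$, and by Wang and Li [21] for all $d$. For compactly supported $G_0$, the scale $\log n/\log\log n$ is known from minimax theory [6] and from work on the support of the constrained NPMLE [12]. For finite $G_0$, Zhang and Volgushev [24] note that the need for a logarithmic factor has remained open, and they remove that factor for the constrained estimator.

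To my knowledge, neither the exact order nor the limit law of $\Lambda_n$ was known, even for standard normal data on the line.

### Results

Put
$$
V_n=\operatorname{vol}\Big\{t\in\mathbb R^d:|t|\le\sqrt{\tfrac12\log n}\Big\},\qquad k_n=\frac{\log n}{\log\log n},\qquad D_n=\frac{k_n^d}{d!}.
$$

**Theorem 1.** For every compactly supported $G_0$,
$$
\frac{\Lambda_n-\mathbb E\Lambda_n}{\sqrt{\operatorname{Var}\Lambda_n}}\Rightarrow N(0,1).
$$
Moreover, $cV_n\le\operatorname{Var}\Lambda_n\le(4+o(1))\mathbb E\Lambda_n\le(4+o(1))D_n$ for some $c>0$.

Let $Z$ be the centred Gaussian field with covariance $e^{-|s-t|^2/2}$. For compact $U\subset\mathbb R^d$, define
$$
\Gamma^0(U)=\max_{\nu\ge0\text{ on }U}\Big\{2\int Z\,d\nu-\iint e^{-|s-t|^2/2}\,d\nu(s)\,d\nu(t)\Big\}.
$$
This is the chi-bar-squared variable of an infinite-dimensional cone. We show that the limits
$$
\alpha_d=\lim_{m\to\infty}m^{-d}\,\mathbb E\Gamma^0([0,m]^d),\qquad \beta_d=\lim_{m\to\infty}m^{-d}\operatorname{Var}\Gamma^0([0,m]^d)
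$$
exist along the integers and lie in $(0,\infty)$.

**Theorem 2.**

(a) If $G_0$ has finite support, then
$$
\mathbb E\Lambda_n=\alpha_dV_n+O\big((\log n)^{(d-1)/2}(\log\log n)^3\big),\qquad\operatorname{Var}\Lambda_n\sim\beta_dV_n .
$$

(b) If $G_0$ is compactly supported and has a nonzero absolutely continuous part, then
$$
\mathbb E\Lambda_n\sim D_n,\qquad\operatorname{Var}\Lambda_n\sim2D_n .
$$
If $G$ is restricted to any closed set containing $\operatorname{supp}G_0$, the statistic is still $(1+o_P(1))D_n$.

**Corollary 3 (Wilks phenomenon).** Let $d=1$ and fix $r\ge1$. Let $T_n$ be twice the log-likelihood ratio for testing "$G$ has at most $r$ atoms" against all $G$. Under every member of the null hypothesis,
$$
\frac{T_n-\alpha_1\sqrt{2\log n}}{\sqrt{\beta_1}\,(2\log n)^{1/4}}\Rightarrow N(0,1).
$$
The same holds for $\Lambda_n$.

**Theorem 4.** In case (a) of Theorem 2, $\mathbb EH^2(\hat f,f_0)\sim\alpha_dV_n/(4n)$. In case (b), $\mathbb EH^2(\hat f,f_0)\sim D_n/(4n)$.

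All results are for fixed $G_0$. I have no closed form for $\alpha_d$ or $\beta_d$. Outside the setting of Corollary 3, the expansions of $\mathbb E\Lambda_n$ are not precise enough to replace it as the centring in Theorem 1.

### Method and credit

The mixing distribution splits into a core, a bulk and an edge. The edge begins near $|t|=\sqrt{(\log n)/2}$, a threshold familiar from [2, 18], and the likelihood is not quadratic there. There are two main new steps.

1. An explicit dual certificate shows that the whole edge contributes only a term of surface order (Section 4).
2. An Efron–Stein argument shows that the variance of this contribution is also of surface order (Section 5). This gives the limit law even for $d\ge2$, where the bound on the edge exceeds the standard deviation.

What remains is a Gaussian projection problem.

The duality is Lindsay's [17]. Hermite expansions were used for this problem in [1, 16, 23]. The polynomial perturbations in Section 6 and the vanishing polynomial in Section 7 are adapted from [23]. The use of Chatterjee's inequality [5] for projections follows [9, 11]. Lemma 5 is a standard net argument [8, 22].

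## 2. Notation and a crude bound

Let $B(r)$ be the closed ball of radius $r$ about $0$. Translate so that $G_0$ has mean zero, and fix $M\ge1$ with $\operatorname{supp}G_0\subset B(M)$. Constants $c,C>0$ depend only on $d$, $G_0$ and parameters declared fixed, and $n$ is large. Put
$$
R=\sqrt{2\log n},\qquad L=\log R,\qquad b=R/2-L,\qquad\bar R=R+L .
$$

We use the following conventions.

- A sequence is *negligible*, written $\epsilon_n$, if it is $O(R^{-A})$ for every $A$.
- An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.
- A random variable is *tame* if its second moment is at most $R^C$. It then has negligible expectation on an event of negligible probability.
- A *cell* is a closed unit cube of the lattice $\mathbb Z^d$.
- $P$ is the law of $X_1$, $P_n$ is the empirical measure, and $\|\cdot\|$ is the norm of $L^2(\mathbb R^d)$.

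Write $f_0=\phi e^\kappa$. Then $\kappa\ge-M^2/2$, $|\nabla\kappa|\le M$ and $0\le\nabla^2\kappa\le M^2\,\mathrm{Id}$. Hence
$$
nf_0\ge e^{RL/2}\ \text{ on }B(R-L+1),\qquad n\int_{|x|>\bar R}|x|^4f_0\le e^{-RL/2}. \tag{2.1}
$$
Define
$$
\Psi_t(x)=\frac{\phi_t(x)}{\sqrt{f_0(x)}}=(2\pi)^{-d/4}\exp\Big(\frac{|t|^2}2-\frac{|x-2t|^2}4-\frac{\kappa(x)}2\Big), \tag{2.2}
$$
and let $\sigma_t=\|\Psi_t\|$ and $\psi_t=\Psi_t/\sigma_t$. Since $\kappa$ is Lipschitz, $\log\sigma_t=|t|^2/2+O(1+|t|)$ and
$$
ce^{-|x-2t|^2/2}\le\psi_t(x)\le Ce^{-|x-2t|^2/8},\qquad\|\psi_t-\psi_s\|\le C|t-s|. \tag{2.3}
$$
For a finite measure $G\ge0$, put
$$
u_G=\sqrt n\,(f_G-f_0)/\sqrt{f_0},\qquad\nu_G(dt)=\sqrt n\,\sigma_t\,G(dt).
$$
Note that $nH^2(f_G,f_0)\le\|u_G\|^2$. Let $\mathcal G(A)$ be the set of probability measures on $B(\bar R)$ with $\sqrt nH(f_G,f_0)\le R^A$.

Projecting the means onto the convex hull of the data increases the likelihood, so $\hat G$ is supported in that hull.

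**Lemma 5.** The variables $X^*=\max_i|X_i|$, $\Lambda_n$ and $nH^2(\hat f,f_0)$ have all moments bounded by powers of $R$. W.o.p., $X^*\le\bar R$, and every $G$ supported in the hull with $\ell_n(G)\ge0$ lies in $\mathcal G(d+2)$.

*Proof.* Let $T\ge2R$. For $G$ on $B(T)$ we have $f_G/\phi\ge e^{-4T^2}$ on $B(3T)$. Truncate the series of $e^{t\cdot x}$ at degree $CT^2$, and round the $O(T^{2d})$ numbers $\int(t/T)^{\mathbf j}e^{-|t|^2/2}dG$ to accuracy $e^{-CT^2}$. This gives a net of at most $\exp(CT^{2d+2})$ probability measures on $B(T)$. Each $G$ has a net point $G'$ with $|\log(f_G/f_{G'})|\le1/n$ on $B(3T)$, and so with $H^2(f_G,f_{G'})\le C/n$.

For each $G'$ we have $\mathbb E\exp\{\frac12\ell_n(G')+\frac n2H^2(f_{G'},f_0)\}\le1$. Also $\mathbb P(X^*>T)\le Ce^{-T^2/8}$. By Markov's inequality and a union bound, with probability at least $1-Ce^{-T^2/8}$, all $G$ as in the statement satisfy
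$$
\ell_n(G)+nH^2(f_G,f_0)\le CT^{2d+2}.
$$
Integrating over $T$ gives the moment bounds. Taking $T=2R$ and using (2.1) gives the rest. ∎

## 3. Consequences of positivity

Let $\mathrm{He}_{\mathbf j}$, $\mathbf j\in\mathbb N^d$, be the Hermite polynomials, normalized in $L^2(\phi)$. We use the classical identities
$$
\int\mathrm{He}_{\mathbf j}\phi_t=\frac{t^{\mathbf j}}{\sqrt{\mathbf j!}},\qquad\int\mathrm{He}_{\mathbf j}^2\phi_t=\prod_{l=1}^d\sum_i\binom{j_l}i\frac{t_l^{2i}}{i!}\le e^{2|t|\sqrt{|\mathbf j|}}, \tag{3.1}
$$
and Mehler's formula
$$
\sum_{\mathbf j}s^{|\mathbf j|}\mathrm{He}_{\mathbf j}(x)^2=(1-s^2)^{-d/2}e^{s|x|^2/(1+s)},\qquad0<s<1. \tag{3.2}
$$
Put $\chi_{\mathbf j}=\mathrm{He}_{\mathbf j}\phi/\sqrt{f_0}$. Then $\|\chi_{\mathbf j}\|\le C$, because $f_0\ge c\phi$.

**Lemma 6.** Fix $A>0$ and $\lambda,\gamma>1$. Let $k$ be the least even integer at least $\lambda k_n$, and let $a=\sqrt k=o(R)$. For $G\in\mathcal G(A)$, define the core $u^c$ by
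$$
u_G=u^c+\int_{|t|>a}\psi_t\,d\nu_G(t).
$$
The following hold uniformly in $G$.

(i) $|u^c(x)|\le e^{Ca^2-c|x|^2}$ for all $x$, and $|u^c(x)|\le e^{-c|x|^2}$ for $|x|\ge2\gamma a$.

(ii) $u^c=\sum c_{\mathbf j}\chi_{\mathbf j}$, with $|c_{\mathbf j}|\le e^{-c|\mathbf j|}$ for $|\mathbf j|>\gamma k$.

(iii) The cell masses $\nu_Q=\nu_G(Q\cap\{a<|t|\le b\})$ satisfy $\sum_Q\nu_Q^2\le C(1+nH^2(f_G,f_0))$.

(iv) $\eta:=G(|t|>b)\le n^{-1/2-c}$. If $G^\flat$ is $G$ conditioned on $B(b)$, then $\|u_{G^\flat}\|\le CR^{A+d}$.

*Proof.* For a signed measure $\mu$, put $c_{\mathbf j}(\mu)=\sqrt{n/\mathbf j!}\int t^{\mathbf j}d\mu$ and
$$
N_j(\mu)=\Big(\sum_{|\mathbf j|=j}c_{\mathbf j}(\mu)^2\Big)^{1/2}=\sqrt{n/j!}\ \Big|\int t^{\otimes j}d\mu\Big|,
$$
where tensors carry the Euclidean norm.

Write $f_G-f_0=2\delta\sqrt{f_0}+\delta^2$ with $\delta=\sqrt{f_G}-\sqrt{f_0}$, and let $|\mathbf j|\le k$. Taking $s=1/100$ in (3.2) gives $|\mathrm{He}_{\mathbf j}(x)|\le n^{o(1)}e^{|x|^2/200}$. On $B(4R)$ this is at most $n^{1/4}$. Outside $B(4R)$ we have $\delta^2\le Ce^{-0.24|x|^2}$. Hence $\int|\mathrm{He}_{\mathbf j}|\delta^2\le n^{-1/2}$, and (3.1) gives
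$$
|c_{\mathbf j}(G-G_0)|\le2R^Ae^{Ma}+1.
$$
Powers of $R$ are at most $e^a$, so $N_j(G-G_0)\le e^{Ca}$ for $j\le k$.

Since $\log k!\sim\lambda\log n$, we have $\sqrt nM^k\le\sqrt{k!}$. Thus $N_k(G)\le e^{Ca}$. As $k$ is even, the average of $(e\cdot t)^k$ over unit vectors $e$ is at least $ck^{-d}|t|^k$. Positivity of $G$ therefore gives
$$
\sqrt n\int|t|^k\,d(G+G_0)\le e^{Ca}\sqrt{k!}. \tag{3.3}
$$

Let $\mu=G|_{B(a)}-G_0$, so that $u^c=\sum c_{\mathbf j}(\mu)\chi_{\mathbf j}$. For $j\le k$, (3.3) gives
$$
N_j(G|_{|t|>a})^2\le e^{Ca}k^{j-k}k!/j!\le e^{Ca},
$$
so $N_j(\mu)\le e^{Ca}$. For $j>k$, it gives
$$
N_j(\mu)^2\le e^{Ca}k^{j-k}k!/j!\le e^{Ca}e^{-k}k^j/j!.
$$
So for each fixed $\varepsilon>0$,
$$
\sum_{\mathbf j}(1+\varepsilon)^{|\mathbf j|}c_{\mathbf j}(\mu)^2\le e^{Ca+\varepsilon k}.
$$
Choosing $\varepsilon$ with $\gamma\log(1+\varepsilon)>\varepsilon$ proves (ii). Cauchy–Schwarz and (3.2) with $s=1/(1+\varepsilon)$ give
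$$
u^c(x)^2\le\exp\Big(Ca+\varepsilon k-\frac{\varepsilon|x|^2}{4+2\varepsilon}\Big).
$$
Choosing $4+2\varepsilon<4\gamma^2$ proves (i).

For (iii), apply (i) with parameters $\lambda',\gamma'>1$ such that $\gamma'^2\lambda'<\lambda$. By (2.3), if $\nu_Q>0$ then $u_G\ge c\nu_Q-\epsilon_n$ on $2Q=\{2t:t\in Q\}$. Wherever $u_G\ge0$,
$$
\sqrt n\,\delta\ge\tfrac13\min(u_G,\sqrt{nf_0}).
$$
By (2.1), it follows that $\sum_Q\min\{(c\nu_Q-\epsilon_n)_+^2,e^{RL/2}\}\le Cn\|\delta\|^2$. The right side is at most $CR^{2A}$, so each minimum equals its first argument. This proves (iii).

For (iv), let $S=\{|x|>R/4\}$. Then $\int_S\phi_t\ge1/2$ for $|t|>b$, so
$$
\frac\eta2\le\int_S(f_G-f_0)+\frac1{\sqrt n}\int_S|u^c|\sqrt{f_0}\le2\|\delta\|\sqrt{P(S)}+\|\delta\|^2+n^{-1/2-c}.
$$
This proves the bound on $\eta$.

By (iii), $u^{\rm mid}=\int_{a<|t|\le b}\psi_t\,d\nu_G$ is $O(R^{A+d})$ in both $L^2$ and $L^\infty$. On $B(2\gamma a)$ we have $\Psi_t\le n^{o(1)}$, so the region $|t|>b$ contributes at most $1$ to $u_G$. On that ball, therefore, $|u_G|\le n^{o(1)}\le\sqrt{nf_0}$, which implies $|u_G|\le3\sqrt n|\delta|$. Together with (i), this gives $\|u^c\|\le CR^{A+d}$. Finally,
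$$
(1-\eta)u_{G^\flat}=u^c+u^{\rm mid}+\eta\sqrt{nf_0}.\qquad∎
$$

## 4. A dual certificate for the edge

Let $\mathcal A=\{t:b<|t|\le\bar R\}$ and $\mathcal S=\{x:2b-2\le|x|\le\bar R+1\}$. Define deterministic functions
$$
\tau=\log\frac{nf_0}{L^2R},\quad\omega^2=1+\frac R{1+|\tau|},\quad g=\frac{L\omega}{\sqrt{nf_0}}1_{\mathcal S},\quad w=\frac1{(1+g)^2},\quad v=1-w .
$$
Then $g/(1+g)\le v\le\min(1,2g)$. The weights $w_i=w(X_i)$ form the certificate. Its margin and its cost are
$$
m_t=\int v\phi_t,\qquad\mathcal E=\sum_i\log^2w_i .
$$

On $\mathcal S$ we have $|\tau|\le CRL$, $|\nabla\tau|\le2R$ and $|\nabla^2\tau|\le C$. The radial derivative of $\tau$ is at most $-R/2$ there. So the integral of $\omega^2$ along any radial segment of $\mathcal S$ is at most $CL$. Since $\log^2w\le4g^2$,
$$
\int_{\mathcal S}\omega^2\le CR^{d-1}L,\qquad\mathbb E\,\mathcal E\le CR^{d-1}L^3. \tag{4.1}
$$

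**Lemma 7.** Let $t\in\mathcal A$ and $x_t=2bt/|t|$.

(a) If $2b-1\le|x|\le\bar R$, then $v(x)\phi_t(x)\le C\omega(x)^2m_t$.

(b) If $|x|\le2b$, then
$$
\Psi_t(x)\le Ce^{-|x-x_t|^2/8}\int_{|z-x_t|\le1}\Psi_t(z)\,dz\le Ce^{-|x-x_t|^2/8}\,\frac{\sqrt n\,m_t}L .
$$

*Proof.* We use a mean value inequality. Suppose $F\ge0$ and $F(x+y)F(x-y)\ge cF(x)^2$ for all $y$ in a symmetric set $S$. The arithmetic–geometric mean inequality then gives $F(x)\le C|S|^{-1}\int_{x+S}F$.

(a) Take
$$
S=\{y:|y|\le1,\ |y\cdot\nabla\tau(x)|\le(1+|\tau(x)|)/2\}.
$$
Its volume is at least $c/\omega(x)^2$. For $y\in S$ we have $\tau(x\pm y)=\tau(x)\pm y\cdot\nabla\tau(x)+O(1)$, and hence $1+|\tau(x\pm y)|\asymp1+|\tau(x)|$. Since
$$
g^2=\Big(\frac1R+\frac1{1+|\tau|}\Big)e^{-\tau}\quad\text{on }\mathcal S,
$$
it follows that $g(x+y)g(x-y)\asymp g(x)^2$.

If $\tau(x)\ge0$, then $\tau(x\pm y)\ge-C$, so $v\asymp g$ at all three points. If $\tau(x)<0$, then $\tau(x\pm y)\le C$, so $v\asymp1$ at all three points. In both cases the mean value inequality applies to $v\phi_t$.

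(b) The point $x_t$ is the projection of $2t$ onto $B(2b)$, so $|x-2t|^2\ge|x-x_t|^2+|x_t-2t|^2$. By (2.2), $\Psi_t(x)\le Ce^{-|x-x_t|^2/8}\Psi_t(x_t)$. The Hessian of $\log\Psi_t$ is bounded, so the mean value inequality applies on the unit ball about $x_t$. On that ball $g\le1$, so $v\ge L/(2\sqrt{nf_0})$. ∎

Let $\bar u=e^{Ca^2-c|x|^2}$ be the envelope in Lemma 6(i) for $A=d+2$ and $\lambda=\gamma=2$. Put $\bar h=\bar u/\sqrt{nf_0}$. Then $\bar h\le n^{-c}$ on $B(\bar R)$. By Markov's inequality, w.o.p.
$$
P_n(1_{B(\bar R)}/f_0)\le e^{L^2/16}. \tag{4.2}
$$

**Lemma 8.** W.o.p., for all $t\in\mathcal A$,
$$
P_n\big[w(1+2\bar h)\phi_t/f_0\big]\le1-m_t/2 .
$$

*Proof.* Let $F_t=1_{B(\bar R)}w\phi_t/f_0$, so that $PF_t\le1-m_t$. On $2b<|x|\le\bar R$, Lemma 7(a) and $w\le v^2/g^2$ give
$$
F_t\le CnL^{-2}m_tv. \tag{4.3}
$$
Using Lemma 7(b) and (2.1) on $B(2b)$, we obtain
$$
\sup F_t\le CnL^{-2}m_t,\qquad PF_t^2\le CnL^{-2}m_t^2 .
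$$

The function $F_z(x)$ is entire in $z\in\mathbb C^d$, and $|F_z|\le CF_t$ when $|z-t|_\infty\le2/R$. For such $z$ and $0<\theta\le c$, Bernstein's bound gives
$$
\mathbb E\exp\{\theta L^2|(P_n-P)F_z|/m_t\}\le4e^{C\theta^2L^2}.
$$
By Cauchy's formula, the supremum of $|(P_n-P)F_s|$ over $|s-t|_\infty\le1/R$ is at most $2^d$ times the average of $|(P_n-P)F_z|$ over the torus of polyradius $2/R$ about $t$. For these real $s$ we also have $m_s\asymp m_t$.

Apply Jensen's and Markov's inequalities with $\theta$ small. With probability at least $1-4e^{-cL^2}$, we get $|(P_n-P)F_s|\le m_s/4$ for all these $s$. A union bound over $CR^{2d}$ centres gives $P_nF_t\le1-3m_t/4$ on $\mathcal A$, w.o.p.

It remains to bound $F_t\bar h=1_{B(\bar R)}w\Psi_t\bar u/(\sqrt nf_0)$. By (4.3), $w\Psi_t\le C\sqrt{nR}\,m_t$ on $2b<|x|\le\bar R$, and Lemma 7(b) covers $B(2b)$. If $|x|\ge R/4$, then $\bar u\le n^{-c}$. Otherwise $|x-x_t|\ge R/2$ and $\bar u\le n^{o(1)}$. Thus $F_t\bar h\le n^{-c}m_t1_{B(\bar R)}/f_0$. Now use (4.2) and $X^*\le\bar R$. ∎

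We now apply the certificate. Let $G\in\mathcal G(d+2)$ and let $\mathcal A'\subset\mathcal A$ be a Borel set. Let $G'$ be $G$ conditioned on the complement of $\mathcal A'$, and put
$$
y=\int_{\mathcal A'}\phi_t\,dG\Big/\int_{\mathcal A'^c}\phi_t\,dG,\qquad y_i=y(X_i).
$$
The denominator is at least $(1-\bar h)f_0$. Also
$$
\ell_n(G)-\ell_n(G')=\sum_i\log(1+y_i)+n\log(1-G(\mathcal A')).
$$
Lemma 8 bounds $\sum w_iy_i$ by $n\int_{\mathcal A'}(1-m_t/2)\,dG$. So w.o.p., simultaneously for all $G$ and $\mathcal A'$,
$$
\ell_n(G)-\ell_n(G')\le\sum_i\big[\log(1+y_i)-w_iy_i\big]-\frac n2\int_{\mathcal A'}m_t\,dG. \tag{4.4}
$$

**Proposition 9.** W.o.p., $2\ell_n(G)\le2\ell_n(G^\flat)+\mathcal E$ for all $G\in\mathcal G(d+2)$. Moreover, for $G=\hat G$ and $\mathcal A'=\mathcal A$, w.o.p. $\sum_i\log^2(1+y_i)\le4\mathcal E$.

*Proof.* Put $\Phi(s)=s-1-\log s\ge0$. Then
$$
\log(1+y)-wy=\Phi(w)-\Phi(w(1+y)),\qquad\Phi(w)\le\tfrac12\log^2w .
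$$
The first claim now follows from (4.4).

For $\hat G$, the left side of (4.4) is nonnegative, so $\sum\Phi(w_i(1+y_i))\le\mathcal E/2$. The second claim follows from $\log(1+y)\le\log_+(w(1+y))+|\log w|$ and $\log_+^2s\le2\Phi(s)$. ∎

## 5. Reduction to a Gaussian problem

Let $\rho=R^{2d+3}$ and
$$
\mathcal K=\{u_G:\ G\text{ a probability measure on }B(b),\ \|u_G\|\le\rho\}.
$$
This is a compact convex subset of $L^2$ containing $0$, and Lemma 6 applies to its members. By Lemmas 5 and 6(iv), $u^\flat:=u_{\hat G^\flat}$ lies in $\mathcal K$ w.o.p.

For a convex set $K\ni0$ and a linear functional $\zeta$, put
$$
J_\zeta(u)=2\zeta(u)-\|u\|^2,\qquad\Gamma_K(\zeta)=\max_KJ_\zeta,
$$
and denote the maximizer by $\hat u_K(\zeta)$. It exists in every case below. Strong concavity gives
$$
\|u-\hat u_K(\zeta)\|^2\le\Gamma_K(\zeta)-J_\zeta(u),\qquad u\in K. \tag{5.1}
$$

Let $W$ be white noise on $L^2(\mathbb R^d)$. We evaluate it on mixtures through a smooth version of $t\mapsto W(\Psi_t)$. Write $\Gamma=\Gamma_{\mathcal K}(W)$ and $\hat u=\hat u_{\mathcal K}(W)$.

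**Proposition 10.** The sample and $W$ can be coupled so that
$$
|\mathbb E(\Lambda_n-\Gamma)|+\operatorname{Var}(\Lambda_n-\Gamma)\le CR^{d-1}L^3 .
$$

*Proof.* **Step 1: finitely many coordinates.** For $|y|\le1/M$, the real part of $e^{\kappa(x+iy)}$ is at least $\cos(1)e^{\kappa(x)}$. So each $u\in\mathcal K$ extends holomorphically to this tube, with $|u(x+iy)|\le n^Ce^{-|x|^2/8}$.

Tile $\mathbb R^d$ by cubes of a small fixed side. Let $(e_j)$ be the orthonormal basis formed by the product Legendre polynomials on these cubes. Put $\varepsilon_j=\sup_{u\in\mathcal K}|\langle u,e_j\rangle|$. Each $e_j$ is orthogonal to polynomials of lower degree. Cauchy's estimates on its cube, with centre $z$, therefore give
$$
\varepsilon_j\le n^Ce^{-|z|^2/16}2^{-\deg e_j}.
$$

Let $I$ index the $e_j$ of degree at most $R^3$ whose cube meets $B(R-L)$. Outside that ball, Lemma 6(i) and (iii) give
$$
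|u(x)|\le e^{-c|x|^2}+R^Ce^{-(|x|-2b)^2/8},\qquad|x|-2b>L .
$$
Combining the last two displays shows that $\sum_{j\notin I}\varepsilon_j$ is negligible.

Let $\Pi$ be the projection onto the span of $(e_j)_{j\in I}$, and put
$$
\xi(x)=\sum_{j\in I}\frac{e_j(x)}{\sqrt{f_0(x)}}\,e_j,\qquad S_n=\sqrt n\,(P_n-P)\xi .
$$
Then $P(\xi\otimes\xi)=\Pi$ and $|I|\le R^C$. By (2.1), $\sup_x\|\xi(x)\|^2/n\le R^Ce^{-RL/2}$.

**Step 2: quadratic expansion.** For $u=u_G\in\mathcal K$, write
$$
\frac{f_G}{f_0}=1+p+q,\qquad p=\frac{\langle\xi,u\rangle}{\sqrt n},\qquad|q|\le\bar q:=\sum_{j\notin I}\frac{\varepsilon_j|e_j|}{\sqrt{nf_0}}. \tag{5.2}
$$
The quantity $\sup_{u,x}|p|$ is negligible. So are the right sides of
$$
nP\bar q^2\le\Big(\sum_{j\notin I}\varepsilon_j\Big)^2,\qquad\mathbb E\sup_u|n(P_n-P)q|\le\sum_{j\notin I}\varepsilon_j,\qquad\mathbb E\|P_n(\xi\otimes\xi)-\Pi\|_{\rm HS}^2\le\frac{P\|\xi\|^4}n .
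$$
Also $P(p+q)=0$. Markov's inequality and Taylor expansion of the logarithm now give, w.o.p. and uniformly on $\mathcal K$,
$$
|2\ell_n(G)-J_{S_n}(u_G)|\le\epsilon_n,\qquad\sum_i\Big(\log\frac{f_G}{f_0}-p\Big)^2(X_i)\le\epsilon_n. \tag{5.3}
$$

**Step 3: coupling.** We use Yurinskii's theorem [19, Chapter 10, Theorem 10]. A sum $S$ of independent centred vectors $\zeta_i\in\mathbb R^N$ can be coupled with a centred Gaussian vector $S'$ of the same covariance so that
$$
\mathbb P(|S-S'|>3\delta)\le CB(1+|\log B|/N),\qquad B=N\delta^{-3}\sum\mathbb E|\zeta_i|^3 .
$$
For $S_n$ and $\delta=e^{-R}$, the bound is negligible. On an enlarged probability space we may write $S'=\Pi W-W(\sqrt{f_0})\Pi\sqrt{f_0}$.

Every $u\in\mathcal K$ is orthogonal to $\sqrt{f_0}$ and satisfies $|W(u-\Pi u)|\le\sum_{j\notin I}\varepsilon_j|W(e_j)|$. Moreover, $\|S_n-S'\|^2$ is tame. Hence
$$
\mathbb E\sup_{u\in\mathcal K}|\langle S_n,u\rangle-W(u)|^2\le\epsilon_n. \tag{5.4}
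$$
It therefore suffices to bound the mean and variance of $\Xi=\Lambda_n-\Gamma_{\mathcal K}(S_n)$.

**Step 4: the mean.** Let $\tilde u=\hat u_{\mathcal K}(S_n)$. By Proposition 9 and (5.3), w.o.p.
$$
\Gamma_{\mathcal K}(S_n)-\epsilon_n\le\Lambda_n\le J_{S_n}(u^\flat)+\mathcal E+\epsilon_n .
$$
By (5.1) and (5.4), it follows that w.o.p.
$$
\max\big\{|\Xi|,\ \|u^\flat-\tilde u\|^2,\ \|u^\flat-\hat u\|^2\big\}\le\mathcal E+\epsilon_n. \tag{5.5}
$$
Since $\Xi$ is tame, (4.1) bounds its mean.

**Step 5: the variance.** Put $\Delta=\log(\hat f/f_0)-\langle\xi,\tilde u\rangle/\sqrt n$. Let $\Xi^{(i)}$ be the value of $\Xi$ after replacing $X_i$ by an independent copy $X_i'$. Let $\delta_i=(\xi(X_i')-\xi(X_i))/\sqrt n$.

The measure $\hat G$ remains a competitor for the new sample. By (5.1),
$$
\Gamma_{\mathcal K}(S_n+\delta_i)\le\Gamma_{\mathcal K}(S_n)+2\langle\delta_i,\tilde u\rangle+\|\delta_i\|^2 .
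$$
Hence $\Xi-\Xi^{(i)}\le2\Delta(X_i)-2\Delta(X_i')+\|\delta_i\|^2$. The Efron–Stein inequality [3, Theorem 3.1] gives
$$
\operatorname{Var}\Xi\le\sum_i\mathbb E(\Xi-\Xi^{(i)})_+^2\le C\,\mathbb E\Big[\sum_i\Delta(X_i)^2+nP\Delta_-^2\Big]+\epsilon_n. \tag{5.6}
$$
Only the negative part of $\Delta$ is needed at the new observation.

With $y$ as in Proposition 9 and $p$ as in (5.2) for $u^\flat$, we have w.o.p.
$$
\Delta=\Big(\log\frac{f_{\hat G^\flat}}{f_0}-p\Big)+\frac{\langle\xi,u^\flat-\tilde u\rangle}{\sqrt n}+\log(1-\eta)+\log(1+y).
$$
Apply (5.3), (5.5), Lemma 6(iv) and Proposition 9 to the four terms in turn. This gives $\sum\Delta(X_i)^2\le C(\mathcal E+1)$ w.o.p.

On $B(\bar R)$ we have $f_{\hat G^\flat}\ge f_0/2$, so the first term is at least $-p^2-2\bar q$. The last term is nonnegative. Outside $B(\bar R)$ we have $\Delta\ge-C|x|^2$, and (2.1) applies. Thus also $nP\Delta_-^2\le C(\mathcal E+1)$ w.o.p.

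It remains to check that the bracket in (5.6) is tame. Optimality of $\hat G$ in the direction of $G_0$ gives $P_n(f_0/\hat f)\le1$. So $\sum\Phi((f_0/\hat f)(X_i))\le\Lambda_n/2$, and
$$
\sum_i\log^2(\hat f/f_0)(X_i)\le C(\Lambda_n+\Lambda_n^2).
$$
Next, $\log(\hat f/f_0)(x)\ge-(|x|+X^*)^2/2$. For $s\le1$ we have $|\log s|\le C(1-\sqrt s)(1+|\log s|)$. With (2.1), these give
$$
nP\big(\log(\hat f/f_0)\big)_-^2\le C(\bar R+X^*)^4\big(1+nH^2(\hat f,f_0)\big).
$$
The terms involving $\tilde u$ contribute at most $C\rho^2(1+P_n\|\xi\|^2)$. Tameness follows from Lemma 5, and (4.1) completes the proof. ∎

## 6. Proofs of Theorems 1 and 2(b)

### Gaussian tools

In finite dimensions, $\Gamma_K(w)=|w|^2-\operatorname{dist}(w,K)^2$ has gradient $2\hat u_K(w)$, and $\hat u_K$ is 1-Lipschitz. The Gaussian Poincaré inequality, and projection onto linear functions of $W$, give
$$
\operatorname{Var}\sum_i\pm\Gamma_{K_i}\le4\,\mathbb E\Big\|\sum_i\pm\hat u_{K_i}\Big\|^2,\qquad4\|\mathbb E\hat u_K\|^2\le\operatorname{Var}\Gamma_K\le4\,\mathbb E\Gamma_K. \tag{6.1}
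$$
The last inequality uses $\|\hat u_K\|^2\le\Gamma_K$, which is (5.1) at $u=0$. With $W'$ an independent copy of $W$, the Gaussian covariance identity reads
$$
\operatorname{Cov}(\Gamma_K,\Gamma_{K'})=4\int_0^1\mathbb E\big\langle\hat u_K(W),\hat u_{K'}(sW+\sqrt{1-s^2}\,W')\big\rangle\,ds. \tag{6.2}
$$

Chatterjee [5, Theorem 2.2] bounds the total variation distance between a $C^2$ function $F$ of a standard Gaussian vector, with $\mathbb EF^4<\infty$, and the matching normal law by
$$
2\sqrt5\,(\mathbb E|\nabla F|^4)^{1/4}(\mathbb E\|\nabla^2F\|_{\rm op}^4)^{1/4}/\operatorname{Var}F .
$$
Gaussian concentration gives $\mathbb E\|\hat u_K\|^4\le C(1+\mathbb E\Gamma_K)^2$. After mollifying $\Gamma_K$, we obtain
$$
d_{\rm Kol}\Big(\frac{\Gamma_K-\mathbb E\Gamma_K}{\sqrt{\operatorname{Var}\Gamma_K}},N(0,1)\Big)\le\frac{C\sqrt{1+\mathbb E\Gamma_K}}{\operatorname{Var}\Gamma_K}. \tag{6.3}
$$

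Statements (6.1)–(6.3) extend to the infinite-dimensional sets used below. Exhaust such a set by increasing polytopes. The values then converge monotonically and in mean square, and the maximizers converge by (5.1).

### Upper bound on the mean

Fix $\lambda,\gamma>1$. Let $\Pi'$ be the projection onto the span of the $\chi_{\mathbf j}$ with $|\mathbf j|\le\gamma k$. Its rank is $N\sim(\gamma\lambda)^dD_n$. Put
$$
Y^2=\sum_{Q\cap B(b)\ne\emptyset}\ \sup_{t\in Q}W((1-\Pi')\psi_t)^2 .
$$
By (2.3) and Dudley's entropy bound, $\mathbb EY^2\le CR^d$. Lemma 6(ii) and (iii) give, for all $u\in\mathcal K$,
$$
W(u)\le\|\Pi'W\|\,\|u\|+CY(1+\|u\|)+\sum_{|\mathbf j|>\gamma k}e^{-c|\mathbf j|}\,|W((1-\Pi')\chi_{\mathbf j})| .
$$
Maximizing over $\|u\|$ yields $\mathbb E\Gamma\le(\sqrt N+CR^{d/2})^2+CR^{d/2}$. Since $R^d=o(D_n)$, letting $\lambda,\gamma\downarrow1$ gives
$$
\mathbb E\Gamma\le(1+o(1))D_n. \tag{6.4}
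$$

### Lower bound on the variance

Let $R/8\le|t|\le R/4$. By (6.4), $\|\hat u\|<\rho$ with probability tending to one. On that event,
$$
z=\frac{u_{\delta_t}-\hat u}{\sqrt n\,\sigma_t}=\psi_t-\frac{\sqrt{f_0}}{\sigma_t}-\frac{\hat u}{\sqrt n\,\sigma_t}
$$
is a feasible direction at $\hat u$, so $\langle\hat u,z\rangle\ge W(z)$. As $\sigma_t\ge n^c$, this gives $\langle\hat u,\psi_t\rangle\ge W(\psi_t)-o_P(1)$ uniformly in $t$.

By Lemma 6(i), we always have $\langle\hat u,\psi_t\rangle\ge-\epsilon_n$. Since $W(\psi_t)$ is standard normal, it follows that $\langle\mathbb E\hat u,\psi_t\rangle\ge c$. By (2.3), the Gram matrix of $(\psi_t)_{t\in\mathbb Z^d}$ has bounded operator norm. Summing over lattice points in the annulus gives
$$
\operatorname{Var}\Gamma\ge4\|\mathbb E\hat u\|^2\ge cR^d. \tag{6.5}
$$

### Proof of Theorem 1

By (6.4) and (6.5), the bound (6.3) for $\Gamma$ is $O(\sqrt{D_n}/R^d)=O((\log\log n)^{-d/2})$. Thus the theorem holds for $\Gamma$. Proposition 10 transfers it to $\Lambda_n$, because $R^{d-1}L^3=o(R^d)$. ∎

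### Proof of Theorem 2(b)

Choose a compact set $\Omega\subset\operatorname{supp}G_0$ of positive volume with $G_0\ge c1_\Omega\,dt$. Fix $0<\lambda<1$ and let $m=\lfloor\lambda k_n\rfloor$. For a polynomial $p=\sum p_{\mathbf j}t^{\mathbf j}$ of degree at most $m$ with $\int_\Omega p=0$, put
$$
u_p=\sqrt n\int_\Omega\Psi_t\,p(t)\,dt .
$$

The Remez inequality [4] states that $\sup_K|p|\le(4d|K|/|S|)^m\sup_S|p|$ for a measurable subset $S$ of a convex body $K$. Apply it with $K=[-M,M]^d$ and $S=\{t\in\Omega:p^2\le2|\Omega|^{-1}\int_\Omega p^2\}$. The coefficients of $p$ are at most $C^m\sup_K|p|$, so
$$
\sup_\Omega|p|+\sum|p_{\mathbf j}|\le C^m\|p\|_{L^2(\Omega)} .
$$
By (3.1), for $|\mathbf j|\le m$,
$$
\Big|\int_\Omega t^{\mathbf j}p\Big|=\sqrt{\mathbf j!/n}\,\big|\langle u_p,\mathrm{He}_{\mathbf j}\sqrt{f_0}\rangle\big|\le C^m\sqrt{m!/n}\,\|u_p\| .
$$
Expanding $\int_\Omega p^2=\sum p_{\mathbf j}\int_\Omega t^{\mathbf j}p$, we get
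$$
\sup_\Omega|p|\le C^m\sqrt{m!/n}\,\|u_p\|\le n^{-c}\|u_p\| .
$$

So $G_0+p1_\Omega\,dt$ is a probability measure whenever $\|u_p\|\le\rho$. Therefore $\mathcal K$ contains the ball $\mathcal K'$ of radius $\rho$ in a subspace of dimension $N=\binom{m+d}d-1\sim\lambda^dD_n$.

The variable $\Gamma_{\mathcal K'}$ is bounded by a $\chi^2_N$ variable, and equals it unless the latter exceeds $\rho^2$. Its mean and variance are thus asymptotic to $N$ and $2N$. By (6.1), (5.1) and (6.4),
$$
\tfrac14\operatorname{Var}(\Gamma-\Gamma_{\mathcal K'})\le\mathbb E\|\hat u-\hat u_{\mathcal K'}\|^2\le\mathbb E(\Gamma-\Gamma_{\mathcal K'})\le(1-\lambda^d+o(1))D_n .
$$
Letting $\lambda\uparrow1$ gives
$$
\mathbb E\Gamma\sim\mathbb E\|\hat u\|^2\sim D_n,\qquad\operatorname{Var}\Gamma\sim2D_n. \tag{6.6}
$$
Proposition 10 gives the claims for $\Lambda_n$. By (5.3) and (5.4), the restricted statistic lies between $\Gamma_{\mathcal K'}-o_P(1)$ and $\Lambda_n$. ∎

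## 7. Finite mixtures

### The stationary problem

Let $\psi_s^0=\sqrt{\phi(\cdot-2s)}$. Then $\langle\psi^0_s,\psi^0_t\rangle=e^{-|s-t|^2/2}$, so we may take $Z(s)=W(\psi_s^0)$. Thus $\Gamma^0(U)=\Gamma_K(W)$ for the cone $K$ generated by $\{\psi^0_s:s\in U\}$.

Let $U$ be a finite union of cells. The kernel is bounded below on $U\times U$, so an optimal measure $\nu_U$ exists. Put $\hat u_U=\int\psi^0_s\,d\nu_U$. Then $\Gamma^0(U)=\|\hat u_U\|^2$. On $\operatorname{supp}\nu_U$, the first-order condition is
$$
\int e^{-|s-t|^2/2}\,d\nu_U(t)=Z(s).
$$
Hence $\nu_U(Q)\le C\sup_Q|Z|$ for every cell $Q$. For any two white noises, however coupled, it follows that
$$
0\le\mathbb E\langle\hat u_U(W),\hat u_{U'}(W')\rangle\le C\sum_{Q\subset U,\ Q'\subset U'}e^{-\operatorname{dist}(Q,Q')^2/2}. \tag{7.1}
$$

**Lemma 11.** The limits $\alpha_d$ and $\beta_d$ exist. If $U$ is tiled by lattice cubes $U_i$ of sides $m_i$, then
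$$
\big|\mathbb E\Gamma^0(U)-\alpha_d|U|\big|\le C\sum m_i^{d-1}.
$$
Along any sequence of sets $U$ with $o(|U|)$ boundary cells, $\operatorname{Var}\Gamma^0(U)/|U|\to\beta_d$.

*Proof.* The kernel is positive, so $\Gamma^0(U)\le\sum\Gamma^0(U_i)$. The competitor $\sum\nu_{U_i}$ has value $\sum\Gamma^0(U_i)-\mathcal X$, where $\mathcal X=\sum_{i\ne j}\langle\hat u_{U_i},\hat u_{U_j}\rangle$. By (5.1),
$$
0\le\sum\Gamma^0(U_i)-\Gamma^0(U)\le\mathcal X,\qquad\Big\|\hat u_U-\sum\hat u_{U_i}\Big\|^2\le\mathcal X .
$$
By (7.1) and (6.1), both the mean and the variance of $\sum\Gamma^0(U_i)-\Gamma^0(U)$ are at most $C\sum m_i^{d-1}$.

Tile a cube of side $mm'$ by cubes of side $m$, and again by cubes of side $m'$. This shows that $m^{-d}\mathbb E\Gamma^0([0,m]^d)$ is Cauchy and is within $C/m$ of its limit. The bound on the mean follows.

For the variance, fix $m$. Tile $U$ by cubes of the grid $m\mathbb Z^d$ and $o(|U|)$ remaining cells. By (6.2) and (7.1), the remaining cells contribute variance $o(|U|)$. The values on the grid cubes form a stationary field with summable covariances, so their sum has variance $(\beta^{(m)}+o(1))|U|$. Here $\beta^{(m)}$ does not depend on the sequence of sets. Hence
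$$
\limsup\Big|\sqrt{\operatorname{Var}\Gamma^0(U)/|U|}-\sqrt{\beta^{(m)}}\Big|\le Cm^{-1/2}.
$$
Let $m\to\infty$. ∎

### The neighbourhood of the true atoms

Now let $G_0$ have atoms $\theta_1,\dots,\theta_r$. Put $Y_Q=\sup_{t\in Q}|W(\psi_t)|$. By (2.3), these variables have uniformly sub-Gaussian tails.

**Lemma 12.** Let $G\ge0$ be a finite measure with compact support, and let $u^0=\sqrt n\int_{B(M+1)}\Psi_t\,d(G-G_0)$. Then
$$
|u^0(x)|\le C\|u_G\|e^{-|x|^2/8},\qquad\sum_Q\nu_G(Q\setminus B(M+1))^2\le C\|u_G\|^2 .
$$
There is a variable $Y_0$, not depending on $G$ and with $\mathbb EY_0^2\le C$, such that
$$
J_W(u_G)\le C\Big(Y_0^2+\sum_{Q:\,G(Q)>0}Y_Q^2\Big). \tag{7.2}
$$

*Proof.* By (3.1), $\sqrt n|\int p\,d(G-G_0)|\le C_p\|u_G\|$ for each fixed polynomial $p$.

For $F\in C^2(B(M+1))$, let $p_F$ be a polynomial matching $F$ and $\nabla F$ at the atoms. Choose it linearly in these data from a fixed finite-dimensional space. For a suitable fixed $N$,
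$$
|F1_{B(M+1)}-p_F|\le C\|F\|_{C^2}\,\varpi,\qquad\varpi(t)=(1+|t|^2)^N\prod_j|t-\theta_j|^2 .
$$
Since $\int\varpi\,d(G+G_0)=\int\varpi\,d(G-G_0)$, we get
$$
\sqrt n\,\Big|\int_{B(M+1)}F\,d(G-G_0)\Big|\le C\|F\|_{C^2}\|u_G\| .
$$

Taking $F(t)=\Psi_t(x)$ proves the first claim. Hence $\|u_G-u^0\|\le C\|u_G\|$. This proves the second claim, because $\langle\psi_s,\psi_t\rangle$ is nonnegative, and is at least $c$ within a cell.

Taking $F(t)=W(\Psi_t)$ gives $|W(u^0)|\le CY_0\|u_G\|$, where $Y_0$ is the $C^2$ norm of this smooth Gaussian field on $B(M+1)$. By Cauchy–Schwarz,
$$
W(u_G)\le C\|u_G\|\Big(Y_0^2+\sum_{G(Q)>0}Y_Q^2\Big)^{1/2},
$$
and (7.2) follows. ∎

### Proof of Theorem 2(a)

Let $\Sigma$ be the union of $\{0\}$ and the hyperplanes $(\theta_i-\theta_j)^\perp$, $i\ne j$. Let $U$ be the union of the cells that lie in $B(b-M)$ and have distance at least $L^2$ from $\Sigma$. Then $|U|=V_n+O(R^{d-1}L^2)$, and $U$ has $o(|U|)$ boundary cells.

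The maximal dyadic cubes in $U$ of side $2^j$ lie within $C(2^j+L^2)$ of $\Sigma\cup\partial B(b)$. Their total volume is at most $CR^{d-1}(2^j+L^2)$. Summing over $j\le CL$ shows that this tiling has $\sum m_i^{d-1}\le CR^{d-1}L^2$. Lemma 11 gives
$$
\mathbb E\Gamma^0(U)=\alpha_dV_n+O(R^{d-1}L^2),\qquad\operatorname{Var}\Gamma^0(U)=(\beta_d+o(1))V_n. \tag{7.3}
$$

For $s\in U$, let $\theta(s)$ be the atom maximizing $\theta\cdot s$, and put $\iota(s)=s+\theta(s)/2$. The map $\iota$ is injective. Its image $T$ lies in $B(b)\setminus B(L^2-M)$, and $B(b)\setminus T$ meets $O(R^{d-1}L^2)$ cells.

On $|x-2s|\le L^2$ we have $\kappa(x)=\theta(s)\cdot x+\text{const}+O(e^{-cL^2})$. By (2.2) and (2.3), $\|\psi_{\iota(s)}-\psi_s^0\|\le e^{-cL^2}$. Dudley's bound on each cell then gives
$$
\mathbb E\sup_{s\in U}|W(\psi_{\iota(s)}-\psi^0_s)|\le\epsilon_n. \tag{7.4}
$$

*Upper bound.* Write $\hat u=u_G=u_1+u_2$, where $u_2=\int_T\psi_t\,d\nu_G$ and $u_1=u_{G|_{T^c}}$. By Lemma 12, $\nu_G(T)\le R^C$ and
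$$
\langle u_1,u_2\rangle\ge\langle u^0,u_2\rangle\ge-\epsilon_n .
$$
Thus $\Gamma\le J_W(u_1)+J_W(u_2)+\epsilon_n$. Apply (7.2) to $u_1$, and pull $u_2$ back to $U$ using (7.4). This gives
$$
\mathbb E\Gamma\le\mathbb E\Gamma^0(U)+CR^{d-1}L^2 .
$$

*Lower bound.* Let $\nu$ be the image of $\nu_U$ under $\iota$. Its mass is at most $R^{d+1}$ w.o.p. On that event, define
$$
G(dt)=(1-\varepsilon)G_0(dt)+\frac{\nu(dt)}{\sqrt n\,\sigma_t},
$$
with $\varepsilon$ chosen to make $G$ a probability measure. Then $u_G=\int\psi_t\,d\nu-\sqrt{f_0}\int\sigma_t^{-1}d\nu$, and $\sigma_t^{-1}$ is negligible on $T$. So w.o.p.
$$
u_G\in\mathcal K,\qquad\|u_G-\hat u_U\|\le\epsilon_n,\qquad J_W(u_G)\ge\Gamma^0(U)-\epsilon_n .
$$
By (5.1), $\|\hat u-\hat u_U\|^2\le\Gamma-\Gamma^0(U)+\epsilon_n$ w.o.p.

All these variables are tame. Combining the two bounds gives
$$
|\mathbb E(\Gamma-\Gamma^0(U))|+\mathbb E\|\hat u-\hat u_U\|^2\le CR^{d-1}L^2. \tag{7.5}
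$$
By (6.1), $\operatorname{Var}(\Gamma-\Gamma^0(U))$ obeys the same bound. Now (6.5) and (7.3) show that $\beta_d>0$, and (6.1) gives $\alpha_d\ge\beta_d/4>0$. Theorem 2(a) follows from (7.3) and Proposition 10. ∎

### Proof of Corollary 3

For $d=1$ we have $V_n=R$, and the error $O(L^3)$ in Theorem 2(a) is $o(\sqrt R)$. Theorem 1 therefore gives the claim for $\Lambda_n$.

Let $G$ maximize $\ell_n$ among measures with at most $r$ atoms, so that $T_n=\Lambda_n-2\ell_n(G)$. Under the null hypothesis $\ell_n(G)\ge0$, so Lemma 5 applies to $G$. The measure $G^\flat$ has at most $r$ atoms. Proposition 9, (5.3), (5.4) and (7.2) give
$$
0\le2\ell_n(G)\le\mathcal E+C\Big(Y_0^2+r\max_{Q\cap B(b)\ne\emptyset}Y_Q^2\Big)+o_P(1)=O_P(L^3).\qquad∎
$$

## 8. Proof of Theorem 4

By (7.3) and (7.5), $\mathbb E\|\hat u\|^2\sim\alpha_dV_n$ in case (a). By (6.6), $\mathbb E\|\hat u\|^2\sim D_n$ in case (b). It therefore suffices to show that
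$$
\mathbb E\big\|2\sqrt n\,(\hat f^{1/2}-f_0^{1/2})-\hat u\big\|^2\le R^{d-1}L^C. \tag{8.1}
$$
The variable inside the expectation is tame, so we may work on the overwhelming events above.

**The bulk.** Take $h=p+q$ as in (5.2). Then
$$
|2(\sqrt{1+h}-1)-h|\le\min(|h|,h^2)\le4p^2+2\bar q .
$$
Hence $2\sqrt n(f_{\hat G^\flat}^{1/2}-f_0^{1/2})$ is within $\epsilon_n$ of $u^\flat$ in $L^2$. The distance from $u^\flat$ to $\hat u$ is controlled by (5.5).

Write $\hat f=(1-\eta)f_{\hat G^\flat}+f_{\mathcal A}$, where $f_{\mathcal A}=\int_{\mathcal A}\phi_t\,d\hat G$. Here $n\eta^2$ is negligible, and the first summand is at least $f_0/2$ on $B(\bar R)$. So it remains to bound the expectation of
$$
n\int_{B(\bar R)}\min(f_{\mathcal A},f_{\mathcal A}^2/f_0)+n\int_{|x|>\bar R}f_{\mathcal A}. \tag{8.2}
$$

**The far tail.** Inequality (4.4) gives
$$
n\int_{\mathcal A}m_t\,d\hat G\le2\sum_i\Phi(w_i)\le\mathcal E. \tag{8.3}
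$$
For $t\in\mathcal A$, a unit vector $e$ and $s\ge s_0\ge\bar R$, we have $\phi_t(se)\le\phi_t(s_0e)e^{-(s-s_0)^2/2}$. Also $v\ge1/2$ on $\bar R\le|x|\le\bar R+1$. Hence $\int_{|x|>\bar R}\phi_t\le Cm_t$, and the second term of (8.2) is at most $C\mathcal E$.

**A local form of (8.3).** Let $\Theta_t=\min(\phi_t,L\Psi_t/\sqrt n)$. The function $\log\Theta_t+|x|^2/4$ is concave. On $\mathcal S$,
$$
c\Theta_t\le v\phi_t\le C\sqrt R\,\Theta_t .
$$
By Lemma 7 and the radial decay just noted, $\Theta_t\le CRm_t$ everywhere. Concavity at the midpoint of $x$ and $z$ therefore gives
$$
(v\phi_t)(x)\,(v\phi_t)(z)\le CR^3m_t^2e^{-|x-z|^2/8}. \tag{8.4}
$$

Fix $z$ with $2b-1\le|z|\le\bar R$. Apply (4.4) to $\hat G$ and
$$
\mathcal A'=\{t\in\mathcal A:(v\phi_t)(z)\ge R^{-d}m_t\}.
$$
Bound the $i$th summand by $\Phi(w_i)$ if $|X_i-z|\le L$, and by $v(X_i)y_i$ otherwise. By (8.4) and (4.2), the summands of the second kind total at most $\epsilon_nn\int_{\mathcal A'}m_t\,d\hat G$. Hence
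$$
n\int_{\mathcal A'}m_t\,d\hat G\le4\sum_{|X_i-z|\le L}\Phi(w_i).
$$
Using Lemma 7(a) on $\mathcal A'$ and (8.3) on its complement, we obtain
$$
nv(z)f_{\mathcal A}(z)\le C\omega(z)^2\mathcal E(z),\qquad\mathcal E(z):=\sum_{|X_i-z|\le L}\Phi(w_i)+R^{-d}\sum_i\Phi(w_i).
$$
Both $\Phi(w)$ and $\Phi(w)^2$ are at most $4g^2$. The radial integration behind (4.1) therefore gives $\mathbb E\,\mathcal E(z)^2\le L^C$.

**Conclusion.** Where $g(z)\le1$, we have $v\ge g/2$, so $nf_{\mathcal A}^2/f_0\le C\omega^2\mathcal E(z)^2$. Where $g(z)>1$, we have $nf_{\mathcal A}\le C\omega^2\mathcal E(z)$. By (4.1), the region $2b-1\le|z|\le\bar R$ contributes at most $R^{d-1}L^C$ to the expectation of (8.2).

Finally, the first inequality of Lemma 7(b) and Young's convolution inequality give
$$
\int_{B(2b)}f_{\mathcal A}^2/f_0\le C\int_{2b-1\le|z|\le2b+1}f_{\mathcal A}^2/f_0 .
$$
On this ring $g\le1$, so the preceding bound applies. This proves (8.1). ∎
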